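\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A'}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\d{{\rm d}}
\def\PU{{\rm PU}}
\def\Diff{{\rm Diff}}
\def\B{{\mathbb H}_{\mathbb C}}
\def\G{\Gamma}
\def\W{{\mathcal W}}
\def\T{{\mathcal T}}
\def\J{{\mathcal J}}
\def\e{\varepsilon}
\def\fd{\longrightarrow}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\ov{\overline}

\title[Harmonic maps and actions on the circle]{Harmonic maps and actions on the circle of lattices of $\PU(m,1)$ and of K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

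\begin{document}
\sloppy

\begin{abstract}
Let $\G$ be a torsion-free lattice in $\PU(m,1)$, $m\geq 2$, uniform or not, or the fundamental group of any compact K\"ahler manifold. We classify the actions of $\G$ on the circle by $C^2$ diffeomorphisms without finite orbit: up to a finite covering, such an action is conjugate to a projective one or factors through a fibration over a curve. In particular, the Euler class of a smooth flat circle bundle over a compact K\"ahler manifold is of type $(1,1)$ and has square zero, and every smooth action on the circle of the group of a fake projective plane has a finite orbit. The proof uses harmonic maps into the Weil--Petersson universal Teichm\"uller space.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Superrigidity describes the linear representations of higher rank lattices. Zimmer's program asks for a similar description when the target is the diffeomorphism group of a compact manifold, and the first manifold to consider is the circle. \'E.~Ghys proved in~\cite{Gh99} that an action on $S^1$ of an irreducible higher rank lattice has a finite orbit unless it comes, up to semi-conjugacy and finite covering, from a ${\rm PSL}(2,\R)$ factor of the ambient group (see also~\cite{BM99} and~\cite{DH20}). A.~Navas proved in~\cite{Na02} that a group with property~(T) acts on $S^1$ by $C^r$ diffeomorphisms, $r>3/2$, only through finite quotients. This takes care of the lattices of ${\rm Sp}(m,1)$, $m\geq2$, and of ${\rm F}_4^{-20}$. At the other extreme, many lattices of ${\rm PO}(m,1)$ surject onto free groups and have a great variety of actions.

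This paper deals with the remaining family, the lattices of $\PU(m,1)$, $m\geq 2$. They have neither higher rank nor property~(T). Some of them do have interesting actions on the circle: R.~Livn\'e~\cite{Li81} found complex hyperbolic surfaces which fiber over a hyperbolic curve, and any action of the group of the base can be pulled back.

The linear representations of these lattices are studied through harmonic maps. In~\cite{KM08}, which is our starting point, V.~Koziarz and J.~Maubon consider representations into $\PU(n,1)$. They construct equivariant harmonic maps of finite energy even when the lattice is not uniform, show that these maps are holomorphic, antiholomorphic or of real rank at most 2, and recover the theorem of M.~Burger and A.~Iozzi on representations with maximal Toledo invariant (see~\cite{BI07} and~\cite{KM17} for other Hermitian targets). The theory of rank 2 harmonic maps applies to all K\"ahler groups. It goes back to J.~Carlson and D.~Toledo~\cite{CT89}, and K.~Corlette and C.~Simpson~\cite{CS08} have classified the representations of projective groups into ${\rm SL}(2,\C)$. Factorization theorems are also known for the isometry group of the infinite dimensional real hyperbolic space, by T.~Delzant and P.~Py~\cite{DP12}, and for the group of formal diffeomorphisms in one variable, by B.~Claudon, F.~Loray, J.~V.~Pereira and F.~Touzet~\cite{CLPT19}. To our knowledge, no classification was known for the diffeomorphism group of the circle.

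\medskip

{\it Throughout the paper, $M$ is either a compact connected K\"ahler manifold or a complex hyperbolic manifold of finite volume, of complex dimension $m\geq 2$, and $\G=\pi_1(M)$.} All actions on $S^1$ preserve the orientation.

A {\it fibration} of $M$ is a holomorphic map onto a curve $\Sigma$ with connected generic fiber; it is required to be algebraic when $M$ is not compact. The image in $\G$ of the fundamental group of a generic fiber is a finitely generated normal subgroup $N$, and $\G/N$ is the fundamental group of $\Sigma$ for the orbifold structure given by the multiple fibers (\cite{No83}, \cite{CKO03}). An action {\it factors through the fibration} if it is trivial on $N$.

\begin{thmA}
Let $\rho:\G\fd\Diff^2_+(S^1)$ be an action without finite orbit. Then there is a finite cyclic group $Z$ of homeomorphisms of $S^1$, commuting with $\rho(\G)$, such that the action of $\G$ on the circle $S^1/Z$
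\begin{itemize}
\item[(i)] either factors through a fibration of $M$ over a hyperbolic $2$-orbifold,
\item[(ii)] or is topologically conjugate to the action on $\partial\B^1$ given by a representation $\G\fd\PU(1,1)$.
\end{itemize}
\end{thmA}

A version up to semi-conjugacy holds for $C^r$ actions, $r>3/2$ (Theorem~\ref{semi}). Both alternatives are needed: the first for Livn\'e's surfaces, the second for irreducible quotients of the bidisc.

\begin{corA}
{\rm (a)} Let $\G$ be a torsion-free lattice in $\PU(m,1)$, $m\geq2$. A faithful action of $\G$ on $S^1$ which is real analytic, or $C^2$ without finite orbit, is conjugate to a finite covering of a faithful projective action.

{\rm (b)} If $M$ is compact, $b_1(M)=0$ and $b_2(M)=1$, then every $C^r$ action of $\G$ on $S^1$, $r>3/2$, has a finite orbit. This applies to the lattices of $\PU(2,1)$ which uniformize the fake projective planes.
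\end{corA}

Here is the strategy. The group $\Diff^2_+(S^1)$ lies in the group $\W$ of Weil--Petersson homeomorphisms, which acts on the negatively curved K\"ahler Hilbert manifold $\T=\PU(1,1)\backslash\W$ studied by L.~Takhtajan and L.-P.~Teo~\cite{TT06}. By passing to the double cover of the circle, we realize $Y={\rm SO}(2)\backslash\W$ as a convex subset of $\T$, and we take $Y$ as our target. It is not locally compact, and we do not try to find a harmonic map for the given action. We minimize the energy over a whole semi-conjugacy class. This is done in section~\ref{exist} and gives the first half of

\begin{thmB}
Every representation $\G\fd\W$ is semi-conjugate to a representation $\G\fd\W$ which admits an equivariant harmonic map $\wt M\fd Y$ of finite energy. Any such map is pluriharmonic and has real rank at most $2$.
\end{thmB}

The second half is proved in section~\ref{pluri}. As for finite dimensional Teichm\"uller spaces (\cite{Sc86}, \cite{DM21}), the Bochner formula shows that a map of larger rank is holomorphic or antiholomorphic. The main point is to exclude this case, which does occur for mapping class groups. The Euler class and the Godbillon--Vey class are both represented by positive $(1,1)$-forms on $Y$, while their product vanishes in the Gelfand--Fuks cohomology of the circle (see~\cite{Fu86}). We show that this relation persists at the critical regularity $H^{3/2}$, and it forces the complex rank to be one.

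Section~\ref{rigid} contains the proofs of Theorem~A, of its corollary, and of the following statement on the real Euler class $e(\rho)\in H^2(M,\R)$. When $M$ is a compact quotient of $\B^m$, of holomorphic sectional curvature $-1$, the invariant of~\cite{KM08} extends from $\PU(1,1)$ to all actions on the circle by the formula
$\tau(\rho)=\frac1{2m}\int_M\langle 2\pi e(\rho),\omega_m\rangle\, dV$, where $\langle\omega_m,\omega_m\rangle=2m$.

\begin{thmC}
Let $M$ be compact and let $\rho:\G\fd\Diff^r_+(S^1)$, $r>3/2$. Then $e(\rho)$ is of type $(1,1)$ and $e(\rho)^2=0$. If $M$ is complex hyperbolic, then $|\tau(\rho)|\leq\frac1m{\rm Vol}(M)$.
\end{thmC}

\begin{rema}
Some regularity is necessary. If $M$ is a Kodaira fibration, $\G$ acts quasisymmetrically on the circle at infinity of the fiber, and $e(\rho)^2=3\,{\rm sign}(M)\neq0$. So Theorems~A and~C fail for quasisymmetric actions. The K\"ahler assumption is necessary too, since the square of the Euler class of $\Diff^\infty_+(S^1)$, as a discrete group, is not zero~\cite{Mor84}. We do not classify $C^2$ actions with a finite orbit, and we do not decide whether a uniform lattice of $\PU(m,1)$ can embed in $\PU(1,1)$.
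\end{rema}

\section{Existence of equivariant harmonic maps}\label{exist}

\subsection{The Weil--Petersson Teichm\"uller space}\hfill

We identify $S^1=\R/2\pi\Z$ with the boundary of the unit disc. Let $\W$ be the set of absolutely continuous orientation-preserving homeomorphisms $h$ of $S^1$ with $\log h'\in H^{1/2}$. It contains $\Diff^r_+(S^1)$ for $r>3/2$. By a theorem of Y.~Shen~\cite{Sh18}, it is the group of quasisymmetric homeomorphisms studied in~\cite{Cu00} and~\cite{TT06}. We set $\T=\PU(1,1)\backslash\W$ (this is $T_0(1)$ in~\cite{TT06}) and $o=[{\rm id}]$. For $\varphi$ holomorphic on the disc, let
$$
\|\varphi\|^2=\int|\varphi|^2(1-|z|^2)^2\,dx\,dy~,\qquad \|\varphi\|_\infty=\sup|\varphi|(1-|z|^2)^2~.
$$
The first norm defines a Hilbert space $A_2$, on which $\|\varphi\|_\infty\leq C\|\varphi\|$. We shall use the following facts.

\smallskip

(T1) The Bers embedding $\beta$ identifies $\T$ with an open subset of $A_2$ on which $\|\cdot\|_\infty\leq6$, and $\beta(o)=0$. The right translations by elements of $\W$ are biholomorphic~\cite{TT06}. The space $\T$ is contractible (\cite{Sh18}, \cite{ST20}).

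\smallskip

(T2) A tangent vector at $o$ is a real vector field $v=\sum v_ne^{ins}\,\partial_s$, taken modulo the terms with $|n|\leq1$. Up to a constant and the choice of an orientation, $\d\beta(v)=\sum_{n\geq2}(n^3-n)v_nz^{n-2}$ (\cite{NV90}, \cite{TT06}). The Weil--Petersson metric is the right-invariant metric given at $o$ by $|v|=\|\d\beta(v)\|$. Thus $|v|^2$ is a constant times $\sum_{n\geq 2}(n^3-n)|v_n|^2$.

\smallskip

(T3) This metric is K\"ahler and real analytic: it has a potential proportional to $\log\det(1-PP^*)$, where the period map $P$ is holomorphic with values in the Hilbert--Schmidt operators. Its sectional curvature is negative. Identify $T^{1,0}_o\T$ with the space of square integrable harmonic Beltrami differentials, and choose the sign of $R$ so that $R(X,X',X,X')$ gives the sectional curvature. Then $R(\mu_1,\bar\mu_2,\mu_3,\bar\mu_4)$ is a positive constant times
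$$
G(\mu_1\bar\mu_2,\mu_3\bar\mu_4)+G(\mu_1\bar\mu_4,\mu_3\bar\mu_2)~,\qquad G(a,b)=\iint G(z,w)a(z)b(w)~.
$$
Here the integrals are taken for the hyperbolic area, and $G(z,w)>0$ is the kernel of the positive operator $(\Delta+2)^{-1}$ of the hyperbolic plane. For all this see~\cite{TT06}.

\smallskip

(T4) If $\|\varphi\|_\infty<2$, the Ahlfors--Weill formula gives a Beltrami coefficient $\mu_\varphi$ on the sphere, symmetric with respect to $S^1$. It depends $\R$-linearly and pointwise on $\varphi$, and $\sup|\mu_\varphi|=\frac12\|\varphi\|_\infty$. Let $w^\mu$ denote the solution of the Beltrami equation which fixes $0,1,\infty$, and let $h_\varphi$ be the restriction of $w^{\mu_\varphi}$ to $S^1$. Then $\beta([h_\varphi])=\varphi$. If $\|\varphi_n\|_\infty\leq1$ and $\varphi_n\to\varphi$ pointwise, then $h_{\varphi_n}\to h_\varphi$ uniformly (see~\cite{Le87}).

\smallskip

A homogeneous Riemannian Hilbert manifold is complete. So the Cartan--Hadamard theorem~\cite{La99} applies: $\T$ is a complete CAT(0) space, and its exponential maps are diffeomorphisms. We write $d$ for the distance.

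\subsection{The target space}\hfill

Let $\iota$ be the rotation of angle $\pi$, $\wh\W$ its centralizer in $\W$, and $Y\subset\T$ its set of fixed points. The set $Y$ is closed and convex. A class $[h]$ lies in $Y$ when $h\iota h^{-1}\in\PU(1,1)$. Since the involutions of $\PU(1,1)$ are conjugate, such a class has a representative in $\wh\W$, which is unique up to composition on the left with a rotation. If $y\in Y$ is close to $o$, then $\varphi=\beta(y)$ is even, and $h_\varphi$ is such a representative.

Each $g\in\W$ has two lifts $\hat g\in\wh\W$ under the covering $z\mapsto z^2$, and all elements of $\wh\W$ arise in this way. We let $\W$ act on $Y$ by
$$
g\cdot[h]=[h\circ\hat g^{-1}]~.
$$
This action is isometric and transitive, and the stabilizer of $o$ is the group of rotations.

We say that $y_n\to y$ {\it weakly} in $Y$ if suitable representatives in $\wh\W$ converge uniformly. The next lemma replaces local compactness.

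\begin{lemma}\label{compact}
If $h_n\in\wh\W$ and $d(o,[h_n])\leq D$, then a subsequence converges uniformly to some $h\in\wh\W$, and $d(o,[h])\leq D$. Consequently, $d$ is lower semicontinuous on $Y\times Y$ for weak convergence.
\end{lemma}

\begin{proof}
Let $0<\e<1$. Choose $\delta>0$ such that $\|\beta(y)\|\leq(1+\e)d(o,y)$ when $d(o,y)\leq\delta$, and such that $\|\varphi\|_\infty\leq1$ and $d(o,[h_\varphi])\leq(1+\e)\|\varphi\|$ when $\|\varphi\|\leq2\delta$. Cut the geodesic from $o$ to $[h_n]$ into $L\geq D/\delta$ equal pieces. By right-invariance, this writes $h_n$ as a product of $L$ elements of $\wh\W$, each of which is the composition of a rotation with some $h_\varphi$, where $\varphi$ is even and $\|\varphi\|\leq(1+\e)D/L$.

Along a subsequence, the rotations converge, and the functions $\varphi$ converge weakly in $A_2$, hence pointwise. By (T4), $h_n$ converges uniformly to a product $h$ of the same form, and $d(o,[h])\leq(1+\e)^2D$. Repeating this on the subsequence with smaller $\e$ gives $d(o,[h])\leq D$. The last assertion follows from $d([h],[h'])=d(o,[h'h^{-1}])$.
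\end{proof}

In particular, if $g_n\in\W$ and $g_n\cdot o$ is bounded, then a subsequence of $g_n$ converges uniformly to an element of $\W$.

\subsection{Minimizing the energy in a semi-conjugacy class}\hfill

Two actions $\rho$ and $\rho'$ on $S^1$ are {\it semi-conjugate} if there is a non-decreasing map $\psi:\R\to\R$, commuting with the translation by $2\pi$, such that for every $\gamma$ we have $\psi\circ\wt\rho(\gamma)=\wt\rho{\,}'(\gamma)\circ\psi$ for suitable lifts to $\R$. This amounts to the equality of the integral bounded Euler classes, and is an equivalence relation. An action is {\it elementary} if it preserves a probability measure. This property and the rotation numbers are invariant under semi-conjugacy. A non-elementary action has a unique minimal set, which is $S^1$ or a Cantor set. Collapsing the gaps gives its {\it minimal model}, which up to conjugacy depends only on the semi-conjugacy class. We refer to~\cite{Gh01} and~\cite{BFH16}. Helly's selection theorem, applied to the maps $\psi$, shows that semi-conjugacy classes are closed in ${\rm Hom}(\G,{\rm Homeo}_+(S^1))$.

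We use the energy of N.~Korevaar and R.~Schoen~\cite{KS93}. For a locally Lipschitz equivariant map $f:\wt M\to Y$, it is $E(f)=\frac12\int_M|\d f|^2dV$.

When $M$ is not compact, its metric in each cusp is $dt^2+e^{-2t}\alpha^2+e^{-t}g$, $t\geq0$, where $\alpha$ is a contact form on the cross-section and $g$ is a metric on its kernel. The volume element is proportional to $e^{-mt}$ (see~\cite[\S1]{KM08}). We put $t=0$ on the compact core.

\begin{lemma}\label{finite}
Every $\rho:\G\fd\W$ admits an equivariant map $\wt M\to Y$ of finite energy.
\end{lemma}

\begin{proof}
For compact $M$, take barycenters of an orbit, weighted by a smooth equivariant partition of unity. For non-compact $M$, the retraction $r$ onto the core has finite energy when $m\geq3$~\cite{KM08}. To include $m=2$, we use the distortion of the center of the Heisenberg group, as in Y.~Shalom's proof that these lattices are square integrable~\cite{Sha00}.

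Lift $r$ to $\wt M$, choose a bounded fundamental domain $D$ in the preimage of the core, and set $f_0(x)=\rho(\gamma)\cdot o$ when $r(x)\in\gamma D$. Two points at bounded distance on a horosphere are joined in it by a path of bounded length tangent to $\ker\alpha$. The map $r$ multiplies the length of such a path by $e^{t/2}$. Hence $f_0(B(x,2))$ has diameter at most $Ce^{t(x)/2}$. Let $f(x)$ be the barycenter of the image by $f_0$ of the normalized volume of $B(x,1)$. The barycenter is 1-Lipschitz for the $L^1$ Wasserstein distance~\cite{St03}, so $|\d f|\leq Ce^{t/2}$. The energy is finite because $\int_0^\infty e^{(1-m)t}dt<\infty$.
\end{proof}

\begin{theo}\label{harmonic}
Every $\rho:\G\fd\W$ is semi-conjugate to some $\rho':\G\fd\W$ for which there is a smooth harmonic map $f:\wt M\to\T$ which takes its values in $Y$, is $\rho'$-equivariant, and has finite energy.
\end{theo}

\begin{proof}
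Consider all pairs made of a representation into $\W$ semi-conjugate to $\rho$ and of an equivariant map into $Y$. Let $(\rho_n,f_n)$ be a sequence of pairs whose energies tend to the infimum $E_0$, which is finite by Lemma~\ref{finite}.

Cover $\wt M$ by a $\G$-invariant locally finite family of small open balls $B$ such that $2B$ embeds in $M$. Let $f_n^B:2B\to Y$ be the energy minimizing map with the same trace as $f_n$. It exists, and its Lipschitz constant on $B$ is bounded in terms of $B$ and of the energy only (\cite[Theorems 2.2 and 2.4.6]{KS93}). Replacing $f_n$ equivariantly by $f_n^B$ gives a competitor, so the energies of $f_n$ and $f^B_n$ on $2B$ differ by $o(1)$. By the convexity inequality of~\cite[\S2.2]{KS93}, $\int_{2B}|\nabla d(f_n,f_n^B)|^2$ is at most a constant times this difference. The Poincar\'e inequality then gives $d(f_n,f_n^B)\to0$ in $L^2(2B)$. Because of the Lipschitz bounds, $d(f_n^B,f_n^{B'})\to0$ at each point of $B\cap B'$.

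After conjugating $\rho_n$ in $\W$, we may assume that $f_n^{B_0}(x_0)=o$ for some fixed $x_0\in B_0$. Then each sequence $f_n^B(x)$, $x\in B$, is bounded. Since $f_n^{\gamma B_0}(\gamma x_0)=\rho_n(\gamma)\cdot o$, Lemma~\ref{compact} gives a subsequence along which $\rho_n$ converges to a representation $\rho':\G\to\W$, semi-conjugate to $\rho$. We may also assume that each $f_n^B$ converges weakly on a countable dense subset of $B$. By the Lipschitz bounds and the semicontinuity of $d$, it converges weakly at every point, and the limits fit together into a locally Lipschitz $\rho'$-equivariant map $f$. Along a further subsequence, $f_n\to f$ weakly almost everywhere.

Let $X$ be a member of a local orthonormal frame, $\Phi_s$ its flow, and $\eta\geq0$ a test function. By Fatou's lemma,
$$
\int\eta\,\frac{d(f,f\circ\Phi_s)^2}{s^2}\leq\liminf_n\int\eta\,\frac{d(f_n,f_n\circ\Phi_s)^2}{s^2}\leq\liminf_n\int\eta\,|\d f_n(X)|^2+O(s)~,
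$$
where $|\d f_n(X)|^2$ is the directional energy density. Letting $s\to0$ and summing over the frame and over a partition of unity, we get $E(f)\leq E_0$. So $f$ is a minimizer. It is locally minimizing among maps into $\T$ as well, since the projection onto $Y$ is 1-Lipschitz.

In the chart $\beta$, $f$ is therefore a Lipschitz weak solution of the harmonic map equation, and its Laplacian is locally bounded. Interior $C^{1,\alpha}$ estimates and Schauder estimates extend to functions with values in a Hilbert space, by composing with linear forms. Hence $f$ is smooth.
\end{proof}

\section{Pluriharmonicity and the rank of the harmonic map}\label{pluri}

In this section, $f:\wt M\to Y\subset\T$ is a harmonic map of finite energy, equivariant under a representation $\G\to\W$. We write $\omega$ for the K\"ahler form of $M$, and $\partial f$ for the restriction of the complexified differential of $f$ to $T^{1,0}\wt M$. The following result completes the proof of Theorem~B.

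\begin{theo}\label{rankone}
The map $f$ is pluriharmonic and real analytic, and $\partial f$ has complex rank at most $1$ everywhere.
\end{theo}

We fix cut-off functions $\eta_L$ on $M$. If $M$ is compact, $\eta_L=1$. Otherwise $\eta_L=\eta(t/L)$, where $\eta$ is non-increasing, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. The gradient and the Hessian of $\eta_L$ are $O(1/L)$.

\subsection{The Bochner formula}\hfill

The next lemma is the analogue for $\T$ of a theorem of G.~Schumacher~\cite{Sc86}.

\begin{lemma}\label{curvature}
We have $R(U,V,\bar U,\bar V)\leq0$ for all $U,V\in T_y\T\otimes\C$. If equality holds for all $U,V$ in a complex subspace of dimension at least $2$, this subspace is contained in $T^{1,0}_y\T$ or in $T^{0,1}_y\T$.
\end{lemma}

\begin{proof}
We may take $y=o$. Write $U=a+\bar b$ and $V=c+\bar e$ with $a,b,c,e$ of type $(1,0)$, and set $\xi(z,w)=a(z)\ov{e(w)}-c(z)\ov{b(w)}$. Expanding with (T3), we find that $-R(U,V,\bar U,\bar V)$ is a positive constant times
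$$
\iint G(z,w)\,\xi(z,z)\ov{\xi(w,w)}+\iint G(z,w)\,|\xi(z,w)|^2~.
$$
Both terms are non-negative, and the second vanishes only if $a\otimes\bar e=c\otimes\bar b$. When $a\neq0$ and $b\neq0$, this forces $V\in\C U$. So a subspace as in the statement lies in $T^{1,0}\cup T^{0,1}$, hence in one of the two.
\end{proof}

Let $\Theta$ be the $(1,1)$-form on $M$ associated with the $J$-invariant part of the pulled-back metric. The formula of Siu and Sampson (\cite{Si80}, \cite{Sa86}) is a pointwise identity, in which the dimension of the target plays no role. It reads
$$
\pm\,\d\d^c\Theta\wedge\omega^{m-2}=\Big(c_1|(\nabla\d f)^{1,1}|^2-c_2\sum_{j,k}R(f_j,f_k,\bar f_j,\bar f_k)\Big)dV~,
$$
where $c_1,c_2>0$ and the $f_j$ are the images by $\partial f$ of a unitary frame. Multiply by $\eta_L$ and integrate by parts twice. The left-hand side gives $O(E(f)/L)$, so both non-negative terms on the right vanish identically. Thus $f$ is pluriharmonic: if $A$ denotes the Christoffel symbols of $\T$ in the chart $\beta$, then in holomorphic coordinates
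\begin{equation}\label{ph}
\partial_j\bar\partial_kf+A(f)(\partial_jf,\bar\partial_kf)=0~.
\end{equation}

The Euclidean trace of~(\ref{ph}) is a semilinear elliptic equation with analytic coefficients, and so $f$ is real analytic. We recall a classical argument which is valid in infinite dimension. After rescaling a small ball, $f$ is $C^{2,\alpha}$-close to a constant on the unit ball. Let $\Psi_a(x)=x+\zeta(x)a$, with $\zeta$ a test function equal to 1 at 0. For small $a$, $f\circ\Psi_a$ has the boundary values of $f$ and solves an equation which depends analytically on $a$. Its linearization is close to the Laplacian, hence invertible under Dirichlet conditions. By the analytic implicit function theorem, $f(a)=f\circ\Psi_a(0)$ is analytic in $a$.

If $\partial f$ has rank at least 2 at some point, Lemma~\ref{curvature} shows that $f$ is holomorphic or antiholomorphic near this point, hence everywhere. It remains to prove Theorem~\ref{rankone} for such maps.

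\subsection{Holomorphic maps and the Godbillon--Vey form}\hfill

Let $P=\{(x,h)\in\wt M\times\wh\W,\ [h]=f(x)\}$. This is a principal circle bundle over $\wt M$. Near a point $(x_0,h_0)$, we can write $h=k\circ h_0$, where $k$ is the composition of a rotation with $h_{\varphi(x)}$, and $\varphi(x)=\beta(f(x)h_0^{-1})$.

For $\mu$ in a small ball of $L^\infty$, the maps $w^\mu$ are bounded in $C^{3/4}(S^1)$, and $w^\mu(z)$ is holomorphic in $\mu$ for each $z$~\cite{AB60}. So $\mu\mapsto w^\mu$ is holomorphic with values in $C^{3/4}(S^1)$. It follows that $k$ is a smooth function on a neighbourhood of $(x_0,h_0)$, with values in ${\rm id}+C^{3/4}(S^1)$.

For a vector $X$ tangent to $P$, consider the vector field on the circle
$$
(X.h)\circ h^{-1}=(X.k)\circ k^{-1}=\sum_{n\in\Z}\theta_n(X)\,e^{ins}~.
$$
It represents the right translate of $\d f(X)$ to $o$. The 1-forms $\theta_n$ vanish for odd $n$, and $\theta_{-n}=\bar\theta_n$. They are invariant under the lifts of the elements of $\G$. The form $\theta_0$ is a connection on $P$. The other $\theta_n$ vanish on the fibers, and rotations act on them by characters. By (T2),
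\begin{equation}\label{norm}
\sum_{n\neq0}|n|^3|\theta_n|^2\leq C|\d f|^2~.
\end{equation}

\begin{lemma}\label{MC}
The forms $\theta_n$ are smooth, and $\d\theta_n=\frac i2\sum_{a+b=n}(a-b)\,\theta_a\wedge\theta_b$.
\end{lemma}

\begin{proof}
We have $2\pi\theta_n(X)=\int_{S^1}(X.k)\,e^{-ink}\,dk$. The Stieltjes integral is a continuous bilinear form on $C^{3/4}\times C^{3/4}$~\cite{Yo36}. So $\theta_n$ is smooth, and we may differentiate under the integral sign. If $X_1,X_2$ are coordinate fields and $k_j=X_j.k$, we get
$$
2\pi\,\d\theta_n(X_1,X_2)=\int e^{-ink}(k_2\,dk_1-k_1\,dk_2)=\int e^{-ins}(U_2U_1'-U_1U_2')\,ds~,
$$
where $U_j=k_j\circ k^{-1}$ belongs to $H^{3/2}$. Expanding $U_1$ and $U_2$ in Fourier series gives the formula.
\end{proof}

Let $c(j,k,l)=(j-k)(k-l)(l-j)$. The Godbillon--Vey form is, up to a constant, the sum of the $c(j,k,l)\,\theta_j\wedge\theta_k\wedge\theta_l$ over $j+k+l=0$. It is formally closed, but the estimate~(\ref{norm}) is too weak to differentiate it term by term. We therefore introduce the logarithmic cut-off $w_N(x)=\max(0,1-\log x/\log N)$, $x\geq1$, and the finite sums
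$$
\Omega_N=\sum_{j+k+l=0}c(j,k,l)\,w_N(j^2+k^2+l^2)\,\theta_j\wedge\theta_k\wedge\theta_l~.
$$

\begin{lemma}\label{GV}
On the kernel of $\theta_0$, $|\d\Omega_N|\leq C(\log N)^{-1/2}|\d f|^4$.
\end{lemma}

\begin{proof}
For $a+b+k+l=0$, set $Q=a^2+b^2+k^2+l^2$ and $Q'=(a+b)^2+k^2+l^2$. We claim that
$$
\d\Omega_N=\frac{3i}2\sum_{a+b+k+l=0}(a-b)\,c(a+b,k,l)\,\big[w_N(Q')-w_N(Q)\big]\,\theta_a\wedge\theta_b\wedge\theta_k\wedge\theta_l~.
$$
Without the term $w_N(Q)$, this is Lemma~\ref{MC}. That term contributes a finite sum, which is zero. Indeed $Q$ is symmetric, and the antisymmetrization of $(a-b)c(a+b,k,l)$ vanishes, since a non-zero alternating polynomial in four variables has degree at least 6.

On $\ker\theta_0$, only non-zero indices occur. Call them $n_1,\dots,n_4$, in decreasing order of absolute value, and note that $|n_1|\leq3|n_2|$. We have $|a-b|\leq CQ^{1/2}$, $|c(a+b,k,l)|\leq CQ'^{3/2}$ and $Q'\leq2Q$. Since $x^{3/2}|\log x|\leq C\min(x,|1-x|)$ on $(0,2]$, the coefficient above is at most
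$$
\frac C{\log N}\,Q\,\min(Q',|Q'-Q|)~.
$$
If $\{k,l\}=\{n_3,n_4\}$, then $Q'\leq6n_3^2$. Otherwise $|Q'-Q|=2|ab|\leq2|n_1n_3|$. In both cases the coefficient is at most $C(\log N)^{-1}|n_1|^{3/2}|n_2|^{3/2}|n_3|$. Moreover, it vanishes unless $k^2+l^2\leq N$, and then $|n_3|\leq N$. Summing first over $n_1$ by the Cauchy--Schwarz inequality, with $n_3$ and $n_4$ fixed, we obtain
$$
|\d\Omega_N|\leq\frac C{\log N}\Big(\sum_{n\neq 0}|n|^3|\theta_n|^2\Big)\Big(\sum_{0<|n|\leq N}|n||\theta_n|\Big)\Big(\sum_{n\neq0}|\theta_n|\Big)~.
$$
By~(\ref{norm}), the second sum is at most $C(\log N)^{1/2}|\d f|$, and the third at most $C|\d f|$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{rankone}]
Let $\chi_N$ be the part of $\Omega_N$ in which no index is zero, and let $v_N=\sum_{k>0}k^3w_N(2k^2)\,i\theta_k\wedge\bar\theta_k$. As $c(0,k,-k)=2k^3$, we have $i\Omega_N=12\,\theta_0\wedge v_N+i\chi_N$. The forms $v_N$, $\chi_N$ and
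$\d\theta_0=2\sum_{j>0}j\,i\theta_j\wedge\bar\theta_j$
descend to $M$, and Lemma~\ref{GV} says that on $M$
\begin{equation}\label{bott}
\big|12\,\d\theta_0\wedge v_N+i\,\d\chi_N\big|\leq C(\log N)^{-1/2}|\d f|^4~.
\end{equation}
The Cauchy--Schwarz inequality, applied to the two largest indices, also gives $|\chi_N|\leq C|\d f|^2\sum_{n\neq0}|\theta_n|$.

Assume now that $f$ is holomorphic or antiholomorphic. Then $\sum_{n\neq0}|\theta_n|$ is bounded on $M$. This is clear if $M$ is compact. Otherwise $\wt M$ is the ball. Translating $f(x)$ to $o$, we deduce from (T1) and Cauchy's inequality that $\|\d\beta(\d f(X))\|_\infty\leq C|X|$. Parseval's formula on the circle $|z|=1-1/p$, $p\geq2$, gives $\sum_{p\leq n<2p}n^6|\theta_n|^2\leq Cp^4$. Hence $\sum_{p\leq n<2p}|\theta_n|\leq Cp^{-1/2}$, which is summable over the powers of 2.

By (T2), the forms $\theta_n$, $n>0$, are all of type $(1,0)$ or all of type $(0,1)$. So $\d\theta_0\wedge v_N\wedge\omega^{m-2}$ is a positive constant times $\sum_{j,k>0}jk^3w_N(2k^2)|\theta_j\wedge\theta_k|^2dV$. Integrate~(\ref{bott}) against $\eta_L\,\omega^{m-2}$, apply Stokes' formula, and let $N\to\infty$. We obtain
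$$
\int_M\eta_L\sum_{j,k>0}jk^3\,|\theta_j\wedge\theta_k|^2\,dV\leq C\int_M|\d\eta_L|\,|\d f|^2\,dV~.
$$
The right-hand side tends to 0 as $L\to\infty$. So the $\theta_n$, $n>0$, are pairwise proportional at every point, and $\partial f$ has rank at most 1.
\end{proof}

\subsection{Factorization through a Riemann surface}\hfill

The following proposition is modelled on results of Carlson and Toledo~\cite{CT89}, N.~Mok~\cite{Mok92}, and Delzant and Py~\cite{DP12}. We give a proof which requires neither that $M$ be compact nor that the action be discrete.

\begin{prop}\label{factor}
Assume that $f$ has real rank $2$ at some point. Then there are a simply connected Riemann surface $S$, a homomorphism $\sigma:\G\to{\rm Aut}(S)$, a $\sigma$-equivariant holomorphic map $F:\wt M\to S$, and a $\G$-equivariant harmonic map $u:S\to Y$ such that $f=u\circ F$.
\end{prop}

We work in the chart $\beta$, and regard $A_2$ as a real Hilbert space. An analytic germ $u$ at $0$ has a complexification $u(z,\bar w)$ with values in $A_2\otimes_\R\C$. We set $u^+(z)=u(z,0)$. If $u$ satisfies~(\ref{ph}), its mixed Taylor coefficients of any given degree are determined by the coefficients of lower degree. This has three consequences.
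\begin{itemize}
\item[(a)] The germ $u$ is determined by $u^+$.
\item[(b)] In one variable, if $u$ is not constant, the leading term of $u-u(0)$ is ${\rm Re}(az^k)$ with $a\neq0$. So $\partial u\neq0$ on a punctured neighbourhood of 0.
\item[(c)] In one variable, if $u^+$ is a series in $z^k$, then $u=u_0(z^k)$ with $u_0$ analytic and harmonic. Indeed,~(\ref{ph}) can be written with the operators $z\partial_z$ and $\bar z\partial_{\bar z}$, which preserve the series in $z^k$ and $\bar z^k$.
\end{itemize}

Call a non-constant harmonic germ in one variable {\it reduced} if it does not factor through a branched holomorphic germ. Call two germs {\it equivalent} if they differ by a biholomorphic change of parameter.

\begin{lemma}\label{local}
Near each point, $f=u\circ q$ with $q$ a holomorphic function and $u$ reduced.
\end{lemma}

\begin{proof}
Near a point where, say, $\partial_1f\neq0$, we have $\partial_jf=a_j\partial_1f$, and~(\ref{ph}) shows that the functions $a_j$ are holomorphic. So $\partial_jf(z,\bar w)=a_j(z)\partial_1f(z,\bar w)$. It follows by analytic continuation that, on any small polydisc, the functions $z\mapsto\lambda f(z,\bar w)$ have pairwise proportional differentials, where $w$ is arbitrary and $\lambda$ is any continuous linear form. By the factorization theorem of J.-F.~Mattei and R.~Moussu~\cite{MM80}, there is a non-constant germ $q$, with $q(0)=0$, such that every $\lambda f^+$ is a convergent series in $q$.

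Choose a holomorphic arc $\ell$ through 0 with $q(\ell(z))=z^k$. By (c), $f\circ\ell=u(z^k)$ with $u$ harmonic. The germs $\lambda f^+$ and $\lambda u^+\circ q$ are series in $q$ which agree along $\ell$, so they are equal. By (a), $f=u\circ q$. If $u$ is not reduced we factor it further; this lowers its order of vanishing, so the process stops.
\end{proof}

\begin{lemma}\label{unique}
Let $u_1,u_2$ be reduced, and let $p_1,p_2$ be non-constant holomorphic germs in one variable, fixing $0$, such that $u_1\circ p_1=u_2\circ p_2$. Then there is a unique biholomorphic germ $\phi$ fixing $0$ with $u_1=u_2\circ\phi$, and $p_2=\phi\circ p_1$.
\end{lemma}

\begin{proof}
Let $u=u_1\circ p_1$. The biholomorphic germs which fix 0 and preserve the non-constant map $u^+$ form a finite cyclic group, of order $k$ say. We choose a coordinate in which it acts by rotations. By (c), $u=u_0(z^k)$. In particular, a reduced germ has no non-trivial symmetry, which gives the uniqueness. The deck group of $p_i$ is a subgroup of order $k_i$, so $p_i=\phi_i(z^{k_i})$ with $\phi_i$ invertible, and $u_i\circ\phi_i=u_0(z^{k/k_i})$. Since $u_i$ is reduced, $k_i=k$. Take $\phi=\phi_2\circ\phi_1^{-1}$.
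\end{proof}

\begin{lemma}\label{separated}
Let $u_1,u_2$ be reduced germs at $0$, of generic real rank $2$. Suppose that $a_n\to0$, $b_n\to0$, and that the germ of $u_1$ at $a_n$ is equivalent to the germ of $u_2$ at $b_n$. Then $u_1=u_2\circ\phi$ for a biholomorphic germ $\phi$ fixing $0$, and $b_n=\phi(a_n)$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Let $\phi_n$ be the equivalence, so that $u_1(z,\bar a_n)=u_2(\phi_n(z),\bar b_n)$ near $a_n$. Note that $u_1(0)=u_2(0)$. Choose $\lambda$ such that $\lambda u_2^+$ is not constant. By the Weierstrass preparation theorem there are discs $\Delta_1,\Delta_2$ such that, for small $a$ and $b$, the equation $\lambda u_1(z,\bar a)=\lambda u_2(z',\bar b)$ defines a curve in $\Delta_1\times\Delta_2$ which is proper of fixed degree over $\Delta_1$. We may assume that $z'$ stays in a compact subset of $\Delta_2$, and that for $a=b=0$ the fiber over 0 is $\{0\}$.

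For $(a,b)=(a_n,b_n)$, let $X_n$ be the irreducible component containing the graph of $\phi_n$. By analytic continuation, $u_1(z)=u_2(z')$ on $X_n$. The curve $X_n$ is the zero set of a monic polynomial in $z'$ whose degree and coefficients are bounded independently of $n$. Along a subsequence, these polynomials converge. On the zero set $X$ of the limit we still have $u_1(z)=u_2(z')$, and every component of $X$ contains the origin. By Lemma~\ref{unique}, all the branches of $X$ at the origin are the graph of one germ $\phi$. So $X$ is the graph of an extension of $\phi$ to $\Delta_1$.

Choose $z_0$ such that $u_2$ is an immersion at $\phi(z_0)$. For $z$ near $z_0$ and $n$ large, the points of $X_n$ above $z$ are close to $\phi(z)$ and have the same image under $u_2$. They are therefore equal to $\phi(z)$. Hence $X_n=X$ and $b_n=\phi(a_n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{factor}]
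For $x\in\wt M$, let $F_0(x)$ be the equivalence class of the germ $u$ of Lemma~\ref{local}. It is well defined, by Lemma~\ref{unique} applied on an arc through $x$. Let $S_0$ be the set of these classes. By (b), the germs of $u$ at the points $z$ near 0 are reduced, and they belong to $S_0$ since $q$ is open. This defines maps from small discs to $S_0$. Each $u$ has generic rank 2, as $f$ is analytic. So by Lemma~\ref{separated} these maps are injective near 0, and the topology they define is Hausdorff. Their transition maps are holomorphic by the definition of equivalence.

Thus $S_0$ is a connected Riemann surface and $F_0$ is holomorphic. Evaluation of germs is a harmonic map $S_0\to Y$, and $\G$ acts on $S_0$ by composition in the target. It remains to lift $F_0$ and this action to the universal cover $S$ of $S_0$.
\end{proof}

\section{Rigidity of actions on the circle}\label{rigid}

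We shall use several times that a finite group of orientation-preserving homeomorphisms of $S^1$ is cyclic, and is centralized by its normalizer, since its elements have distinct rotation numbers.

\subsection{Classification up to semi-conjugacy}\hfill

\begin{theo}\label{semi}
Let $\rho:\G\fd\W$ be non-elementary, with minimal model $\rho_0$. There are a non-elementary representation $\sigma:\G\fd\PU(1,1)$ and a non-constant $\sigma$-equivariant holomorphic map $F:\wt M\to\B^1$ such that
\begin{itemize}
\item[(i)] either $\sigma(\G)$ is a lattice and $\rho_0(\ker\sigma)$ is finite,
\item[(ii)] or $\sigma(\G)$ is dense, and there is a finite cyclic group $Z$ commuting with $\rho_0(\G)$ such that the action induced by $\rho_0$ on $S^1/Z$ is conjugate to $\sigma$.
\end{itemize}
\end{theo}

\begin{proof}
Let $\rho'$ and $f$ be given by Theorem~\ref{harmonic}. The action $\rho'$ is non-elementary, so $\rho'(\G)$ is not solvable. Recall that the stabilizer in $\W$ of a point of $Y$ is conjugate to the group of rotations. In particular $f$ is not constant.

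Suppose that $f$ has real rank at most 1. Near a generic point, $f=\ell\circ w$, with $\ell$ a curve of unit speed and $w$ a real submersion, and the harmonic map equation shows that $\ell$ is a geodesic. By analyticity, the whole image of $f$ lies in one complete geodesic, which is then $\G$-invariant. So $\rho'(\G)$ is an extension of a subgroup of ${\rm Isom}(\R)$ by an abelian group, a contradiction.

Hence Proposition~\ref{factor} applies. Let $Z$ be the pointwise stabilizer of $u(S)$ in $\W$. It is conjugate to a closed group of rotations, and it is normalized by $\rho'(\G)$. If it were infinite, its unique invariant probability measure would be $\G$-invariant. So $Z$ is finite. As $\rho'(\ker\sigma)\subset Z$, the group $\sigma(\G)$ is not solvable, and so $S\neq\C$. Nor is $S$ the sphere, since the squared distance from $u$ to a point is subharmonic. Therefore $S=\B^1$, and $\sigma(\G)$ is a non-elementary subgroup of $\PU(1,1)$. It is either discrete or dense.

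\smallskip

{\it Case 1: $\sigma(\G)$ is discrete.} It is finitely generated. If it were not a lattice, the Riemann surface $\sigma(\G)\backslash\B^1$ would have a Green function $g$. Then $e^{-g}$ would pull back to a non-constant bounded subharmonic function on $M$. This is impossible on a complete manifold of finite volume. Since $\rho_0$ is also the minimal model of $\rho'$, we get (i).

\smallskip

{\it Case 2: $\sigma(\G)$ is dense.} Consider the group
$$
H=\{(g,a)\in\W\times\PU(1,1),\ g\cdot u=u\circ a\}~,
$$
with the uniform topology on the first factor. Suppose that $(g_n,a_n)\in H$ and $a_n\to a$. Then $g_n\cdot o$ is bounded, so by Lemma~\ref{compact} a subsequence of $g_n$ converges to some $g\in\W$, and $g\cdot u=u\circ a$. The projection $H\to\PU(1,1)$ is thus proper. Its image is closed and dense, and its kernel is $Z$.

So $H/Z=\PU(1,1)$ acts continuously on $S^1/Z$, and the action of $\G$ on this circle is the composition of this action with $\sigma$. A non-trivial continuous action of $\PU(1,1)$ on a circle is conjugate to the standard one~\cite[\S4.1]{Gh01}. Finally, the minimal set of $\rho'$ is $Z$-invariant, so it is the whole circle, and $\rho'$ is conjugate to $\rho_0$. This gives (ii).
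\end{proof}

\subsection{The gaps of the minimal set}\hfill

To pass from the minimal model to the action itself, we combine W.~Thurston's stability argument~\cite{Th74} with a random walk on the set of gaps.

\begin{prop}\label{gaps}
Let $\Lambda<\Diff^2_+(S^1)$ be finitely generated and non-elementary. A finitely generated normal subgroup $N$ of $\Lambda$ which fixes the minimal set pointwise is trivial.
\end{prop}

\begin{proof}
Suppose that $N$ acts non-trivially on a gap $J_0$, and let $\J$ be the $\Lambda$-orbit of $J_0$. Let $\nu$ be the uniform measure on a finite symmetric generating set of $\Lambda$ containing the identity, and $\Pi$ the associated averaging operator on functions on $\J$. An invariant mean on $\J$ would give an invariant probability measure on $S^1$. So $\J$ is infinite and, by Kesten's criterion, the norm $\kappa$ of $\Pi$ on $\ell^2(\J)$ is less than 1. Fix $\e>0$ with $2\e<-\log\kappa$.

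Let $\mathcal A$ be a finite symmetric generating set of $N$. For $J\in\J$, $x\in J$ and $n\in N$, set
$$
D_x(n)=\frac{n(x)-x}{|J|}~,\qquad s(J)=\max_{x\in J}\,\max_{n\in\mathcal A}|D_x(n)|>0~.
$$
As $n$ preserves $J$, its derivative on $J$ is $1+O(|J|)$. Hence $s(J)\leq C|J|$, and $s\in\ell^2(\J)$. For fixed $n,n_1,n_2\in N$ and $g\in\Lambda$, the mean value theorem gives
\begin{align*}
D_x(n_1n_2)&=D_x(n_1)+(1+O(|J|))\,D_x(n_2)~,\\
D_{gx}(n)&=(1+O(|J|))\,D_x(g^{-1}ng)~.
\end{align*}
The group $\Lambda$ acts on the finite dimensional space $V={\rm Hom}(N,\R)$, which we endow with the norm $\|v\|=\max_{\mathcal A}|v|$. Let $J_i\in\J$ be distinct gaps, and let $x_i$ realize the maximum in $s(J_i)$. By the first formula, a subsequence of $D_{x_i}/s(J_i)$ converges to a unit vector $v\in V$. By the second, along this subsequence,
\begin{equation}\label{limit}
\liminf_i\frac{s(gJ_i)}{s(J_i)}\geq\|g\cdot v\|\quad\mbox{for all }g\in\Lambda~.
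\end{equation}

We claim that for some $p\geq1$, $\int\log\|g\cdot v\|\,d\nu^{*p}(g)\geq-\e p$ for all unit vectors $v$. Otherwise, choose a vector $v_p$ violating this for each $p$. The measures $\frac1p\sum_{j<p}\nu^{*j}*\delta_{[v_p]}$ accumulate on a stationary measure on ${\mathbb P}(V)$ for which the mean of $\log(\|g\cdot v\|/\|v\|)$ is negative. The same is true of one of its ergodic components. By a theorem of H.~Furstenberg and Y.~Kifer~\cite{FK83}, the mean for an ergodic stationary measure is the top Lyapunov exponent of the walk on some non-zero invariant subspace $V'$. But this exponent is at least $\frac1{\dim V'}\int\log|\det g_{|V'}|\,d\nu$, which is 0 since $\nu$ is symmetric. This proves the claim.

By~(\ref{limit}) and the claim, $\Pi^p\log s\geq\log s-2\e p$ outside a finite set $\J_0\subset\J$. Thus $\Pi^p\log s\geq\log s-2\e p-C{\bf 1}_{\J_0}$ everywhere. Since $\sum_j\Pi^{jp}{\bf 1}_{\J_0}(J_0)$ converges, iteration gives
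$$
(\Pi^{kp}\log s)(J_0)\geq-2\e kp-C'~.
$$
On the other hand, Jensen's inequality gives
$$
(\Pi^{kp}\log s)(J_0)\leq\log(\Pi^{kp}s)(J_0)\leq kp\log\kappa+\log\|s\|_{\ell^2}~.
$$
For large $k$, this contradicts the choice of $\e$.
\end{proof}

\subsection{Proof of Theorem A}\hfill

Suppose first that $\rho$ preserves a probability measure. The rotation number is then a homomorphism on $\G$, whose kernel fixes the support of the measure pointwise. There is no finite orbit and $\G$ is finitely generated, so some element has irrational rotation number. By Denjoy's theorem, the measure has full support and no atom. Hence $\rho$ is conjugate to an action by rotations, and (ii) holds.

Suppose now that $\rho$ is non-elementary, and apply Theorem~\ref{semi}.

If $\sigma(\G)$ is dense, so is a torsion-free subgroup of finite index, which therefore contains an elliptic element of infinite order. Then some $\rho(\gamma)$ has irrational rotation number. By Denjoy's theorem, $\rho$ is minimal, so $\rho=\rho_0$ and (ii) holds.

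If $\sigma(\G)$ is a lattice, $F$ induces a non-constant holomorphic map $M\to\sigma(\G)\backslash\B^1$. When $M$ is not compact, it is quasi-projective~\cite{Mok12}, and this map is algebraic by Borel's extension theorem~\cite{Bo72}, applied on a finite cover. The Stein factorization is a fibration $M\to\Sigma$. The image $N$ of the group of a generic fiber lies in $\ker\sigma$, since $\sigma(N)$ fixes a generic point of $\B^1$. The orbifold $\Sigma$ is hyperbolic because its group surjects onto $\sigma(\G)$.

The group $N_0=N\cap\ker\rho_0$ has finite index in $N$. It is thus finitely generated; it is normal in $\G$, and $\rho(N_0)$ fixes the minimal set pointwise. By Proposition~\ref{gaps}, $\rho(N_0)$ is trivial. So $Z=\rho(N)$ is a finite normal subgroup of $\rho(\G)$, hence cyclic and central, and the action on $S^1/Z$ factors through the fibration. \qed

\subsection{Proofs of Corollary A' and of Theorem C}\hfill

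\begin{proof}[Proof of Corollary A']
(a) The lattice $\G$ is torsion-free and has cohomological dimension at least 3, so it does not embed in the group of a 2-orbifold. For a faithful action without finite orbit, the kernel of the action on $S^1/Z$ is finite, hence trivial. This excludes case (i) of Theorem~A, and shows that the representation in case (ii) is faithful.

A faithful real analytic action has no finite orbit. Otherwise a subgroup of finite index would embed in the group of formal diffeomorphisms of $(\C,0)$. By~\cite{CLPT19}, a representation of a quasi-projective group into this group has virtually abelian image or, modulo the center of its image, factors through the group of a 2-orbifold. Both are impossible here, since lattices of $\PU(m,1)$ have trivial center.

(b) Suppose that $\rho$ is non-elementary, and let $\omega_1$ be the K\"ahler form of $\B^1$. With $F$ as in Theorem~\ref{semi}, $F^\star\omega_1$ is a non-zero closed semi-positive $(1,1)$-form on $M$, with square zero. Its class is not zero, and so it cannot be a multiple of the K\"ahler class. This contradicts $b_2(M)=1$. Hence $\rho$ preserves a probability measure. Since $b_1(M)=0$, the rotation number homomorphism has finite image, and the points of the support have finite orbits.
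\end{proof}

\begin{proof}[Proof of Theorem C]
If $\rho$ is elementary, then $e(\rho)=0$. Otherwise $e(\rho)=e(\rho_0)$, and we apply Theorem~\ref{semi}, setting $Z=\rho_0(\ker\sigma)$ in case (i). The Euler class of the action on $S^1/Z$ is $|Z|\,e(\rho)$. In case (ii), it equals $\pm e(\sigma)$. In case (i), this action factors through $\sigma(\G)$, which is a uniform lattice because $M$ is compact. The space $H^2(\sigma(\G),\R)$ is spanned by the Euler class of the standard action. So by the Milnor--Wood inequality for surface groups (see~\cite{Gh01}), $|Z|\,e(\rho)$ is $e(\sigma)$ times a constant in $[-1,1]$. In both cases,
$$
2\pi e(\rho)=a\,[F^\star\omega_1]\quad\mbox{with }|a|\leq1~.
$$
This class is of type $(1,1)$ and has square zero. If $M$ is complex hyperbolic, the Schwarz--Pick lemma gives $0\leq\langle F^\star\omega_1,\omega_m\rangle\leq2$, and integrating yields $|\tau(\rho)|\leq\frac1m{\rm Vol}(M)$.
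\end{proof}

\end{document}
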